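# Universality Of Eigenvalue Correlation Functions In Strongly And Weakly Non-Hermitian Symplectic Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local eigenvalue correlations of non-Hermitian symplectic ensembles have so far been found one solvable weight at a time. We prove that they are universal. The Green's function inverts a Toeplitz operator built from the complex ensemble with the same weight, and a positivity identity shows that this inversion commutes with the large $N$ limit. At strong non-Hermiticity we obtain all correlation functions for general analytic potentials with a regular droplet, in the bulk and at the edge, on and off the real axis. At weak non-Hermiticity we obtain them in the bulk for confining $C^2$ potentials and a general transverse profile.

## I. Introduction

The non-Hermitian symplectic ensemble goes back to Ginibre [1], and its correlations at the origin were computed by Mehta [2]. Hastings [3] used a fermionic mapping to find the correlation functions for Gaussian weights, at strong non-Hermiticity and, in a circular geometry, in the weakly non-Hermitian regime of [4]. Kanzieper [5] gave a Pfaffian formula valid for any weight. Scaling limits have since been found for the Ginibre and elliptic ensembles [6–9], for spherical and Wishart ensembles [10], and for other solvable models. Most recently, Atacan, Aygün and Lee [11] treated products of induced Ginibre matrices, both on and off the real axis.

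These calculations rest on explicit formulas for the kernel at finite $N$. For a general potential, Akemann, Byun and Kang [7] found the form that a limit must take if it exists and is translation invariant. Byun, Ebke and Seo [9] proposed deducing universality from that of the complex ensemble, where it is known [12–14]. To our knowledge, convergence for a general potential has remained open. The purpose of this paper is to prove it.

Consider $N$ conjugate pairs $z_j,\bar z_j$ with the joint probability distribution

$$
P_N=\frac1{Z_N}\prod_{j}|z_j-\bar z_j|^2e^{-q(z_j)}\prod_{j<l}|z_j-z_l|^2|z_j-\bar z_l|^2 ,\tag{1}
$$

where $q(\bar z)=q(z)$. Let $R_k$ be the $k$-point function of $z_1,\dots,z_N$ with respect to Lebesgue measure. Then $\rho_k=2^kR_k$ is the $k$-point function of the eigenvalues in the upper half plane. A real affine change of variable preserves the form (1). We write $\zeta=X+iY$ for the macroscopic coordinate and $z=x+iy$ for the microscopic one, and we put $n=2N$. The strongly and weakly non-Hermitian ensembles are defined by

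$$
q=nQ(\zeta)\tag{2}
$$

and

$$
q=nV(X)+U(X,nY),\tag{3}
$$

respectively. The Gaussian models have $Q=|\zeta|^2$, or $V\propto X^2$ and $U(X,y)=ay^2$.

Section II proves a general result which passes from the complex ensemble to the symplectic one near the real axis. Section III applies it to (2) and also treats points off the axis. Section IV applies it to (3). Section V states the resulting correlation functions.

The main results are equations (28) and (29) at strong non-Hermiticity, and equation (30) at weak non-Hermiticity. The general convergence result is equation (15).

## II. Toeplitz Mapping and Green's Function

We first identify the Green's function with the inverse of a Toeplitz operator. Then we bound it uniformly in $N$, and finally we take the limit.

Throughout, $\langle F,F'\rangle=\int F\,\overline{F'}\,d^2z$, and $y$ also denotes multiplication by $\operatorname{Im}z$. The disc of center $c$ and radius $r$ is $D(c,r)$. Constants $C$ do not depend on $N$. We assume that $q$ is $C^2$ and that $|z|^{2n}e^{-q}$ is integrable, as it is for large $N$ in our applications.

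### A. Toeplitz Mapping

Choose a continuous function $s$ with $|s|^2=e^{-q}$ and $s(\bar z)=\overline{s(z)}$. Let $W_N\subset L^2(\mathbb C)$ consist of the functions $fs$, with $f$ a polynomial of degree less than $n$. Its reproducing kernel $K_N$ is the correlation kernel of the complex ensemble, which has $n$ particles and density proportional to $\prod_{j<l}|z_j-z_l|^2\prod_j e^{-q(z_j)}$.

Let $\chi(z)=\prod_{j<N}(z-z_j)(z-\bar z_j)$, and average over $N-1$ pairs with the same $q$ to define

$$
L(z,w)=\frac{NZ_{N-1}}{Z_N}\,s(z)\overline{s(w)}\;\mathbb E_{N-1}\big[\chi(z)\overline{\chi(w)}\big].\tag{4}
$$

This kernel is positive semidefinite, and $R_1(z)=4y^2L(z,z)$. The Green's function is

$$
G_N(z,w)=-4i(z-\bar w)L(z,w).\tag{5}
$$

It satisfies $G_N(w,z)=\overline{G_N(z,w)}$ and $G_N(\cdot,w)\in W_N$. The representation by characteristic polynomials is known [15].

To find the equation obeyed by $G_N$, interpolate $f$ at the $n$ eigenvalues. A node $u$ contributes

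$$
f(u)\,\frac{(z-\bar u)\chi(z)}{(u-\bar u)\chi(u)}
$$

to $f(z)$, where $\chi$ is formed from the other pairs. Now average with (1). The $n$ terms have equal means, and the denominator cancels against the factor $|u-\bar u|^2|\chi(u)|^2$ in the distribution. This gives

$$
F(z)=\langle yF,\,G_N(\cdot,z)\rangle\qquad(F\in W_N).\tag{6}
$$

Thus $G_N$ inverts the Toeplitz operator obtained by compressing $y$ to $W_N$. A related link between the skew product and multiplication by $z$ is used in [16].

Write $(u_1,\dots,u_{2k})=(z_1,\bar z_1,\dots,z_k,\bar z_k)$. The Pfaffian formula [5], which is Wick's theorem in the language of [3], reads $R_k=\prod_j(\bar z_j-z_j)\operatorname{Pf}[\varkappa(u_a,u_b)]$. Here $\varkappa(z,w)$ is a constant multiple of

$$
s(z)s(w)\sum_{a,b=0}^{n-1}z^a(B^{-1})_{ab}w^b,\qquad B_{ab}=\int z^a\bar z^b\,y\,e^{-q}\,d^2z .
$$

By (6), $G_N(z,\bar w)$ is also such a multiple. Fixing the constant from $k=1$, we have

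$$
\rho_k=y_1\cdots y_k\,\operatorname{Pf}\big[G_N(u_a,\bar u_b)\big]_{a,b=1}^{2k}.\tag{7}
$$

The symbol $y$ changes sign, so (6) gives no direct control of $G_N$. The following identity does. Let $x_0$ be real, and let $g\in W_N$ vanish at $x_0$. Since $G_N(x_0,x_0)=0$, we can define $d\in W_N$ by

$$
G_N(z,x_0)-g(z)=-4i(z-x_0)\,d(z).
$$

Take the inner product of $yd$ with both sides. Equation (6) and $\operatorname{Re}[4i(\bar z-x_0)]=4y$ give

$$
4\|yd\|^2=\operatorname{Re}\big[d(x_0)-\langle yd,g\rangle\big].\tag{8}
$$

The left side measures the distance from $g$ to the Green's function, and the right side measures the failure of $g$ to solve (6).

### B. Eigenvalue Density

Identity (8) needs one argument on the real axis. To move it off the axis we need a bound on the density. We obtain one by adapting Thoma's isotropic averaging [17] to the distribution (1).

Suppose that $\Delta q\le C_0$ on $D(c,R)$, where $R\ge1$, $C_0\geq 0$ and $\Delta=\partial_x^2+\partial_y^2$. If $w$ is uniformly distributed on this disc and $b$ is any point, then

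$$
\begin{aligned}
\mathbb E\,q(w)&\le q(c)+C_0R^2/8,\\
\mathbb E\log|\operatorname{Im}w|&\ge\log(1+|\operatorname{Im}c|)-C,\\
\mathbb E\log|w-b|&\ge\log R-\tfrac12 .
\end{aligned}\tag{9}
$$

The first inequality holds because $C_0|z|^2/4-q$ is subharmonic. For the second, scale to $R=1$; then $\mathbb E\log|\operatorname{Im}w|-\log(1+|\operatorname{Im}c|)$ is continuous in $\operatorname{Im}c$ and tends to zero at infinity. The third holds because its left side is smallest at $b=c$.

Let $\Psi\ge0$ be continuous, with $\log\Psi+q$ subharmonic. Equation (9) and Jensen's inequality give

$$
(1+|\operatorname{Im}c|)^2\,\Psi(c)\le C\int_{D(c,1)}y^2\,\Psi\,d^2z .\tag{10}
$$

In particular $\Psi(c)\le C\int_{D(c,1)}\Psi$. This applies to $\Psi=|F|^2$ with $F\in W_N$, and to $\Psi(z)=L(z,z)$.

Now suppose that $\Delta q\le C_0$ on $D(c,100\sqrt{\log N})$, with $N\ge2$. Let $\mathcal N_r$ count the $z_j$ in $D(c,r)$. From (1),

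$$
R_k=\Phi\,\prod_{j<l\le k}|z_j-z_l|^2\prod_{j\le k}y_j^2e^{-q(z_j)},
$$

where $\Phi$ is $\prod_{j<l\le k}|z_j-\bar z_l|^2$ times an integral of squared moduli of polynomials. Hence $\log\Phi$ is subharmonic in each variable separately.

Take $z_1,\dots,z_k\in D(c,r)$ with $r\ge1$, and average $\log R_k$ over independent uniform points $w_j\in D(z_j,9r)$. Since $|z_j-z_l|\le2r$ and $2\sqrt e/9<1/e$, the last line of (9) gives

$$
\log|z_j-z_l|\le\mathbb E\log|w_j-w_l|-1 .
$$

Using the other two lines and the sub-mean property of $\log\Phi$, we find

$$
R_k(z_1,\dots,z_k)\le e^{-k(k-1)+Ckr^2}\,\mathbb E\,R_k(w_1,\dots,w_k).
$$

Take $r$ to be an integer and $k=k_0r^2$, where $k_0\ge14$ is a large integer depending only on $C_0$. Integration over $D(c,r)^k$ bounds the $k$-th factorial moment of $\mathcal N_r$ by $e^{-k^2/2}\,\mathbb E\mathcal N_{10r}^k$. This is trivially true also for $k>N$. Since

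$$
\mathcal N^k\le(2k)^k+2^k\mathcal N(\mathcal N-1)\cdots(\mathcal N-k+1),
$$

we obtain

$$
\|\mathcal N_r\|_{L^k}\le2k+2e^{-k/2}\|\mathcal N_{10r}\|_{L^k}.\tag{11}
$$

Put $k_j=100^jk_0$ and $\mu_j=\|\mathcal N_{10^j}\|_{L^{k_j}}$. Let $J$ be the first index with $k_J\ge2\log N$. No count exceeds $N$, so (11) gives $\mu_J\le3k_J$. If $\mu_{j+1}\le3k_{j+1}$, then

$$
\mu_j\le2k_j+600\,k_je^{-k_j/2}\le3k_j .
$$

Therefore $\mathbb E\mathcal N_1\le3k_0$. The largest disc used has radius $10^{J+1}\le100\sqrt{\log N}$.

Equation (10) now gives $L(c,c)\le C(1+|\operatorname{Im}c|)^{-2}$. By (5) and the Cauchy–Schwarz inequality,

$$
|G_N(z,w)|\le\frac{C\,|z-\bar w|}{(1+|\operatorname{Im}z|)(1+|\operatorname{Im}w|)}\tag{12}
$$

whenever $\Delta q\le C_0$ within distance $100\sqrt{\log N}$ of both $z$ and $w$.

### C. Limit of the Green's Function

Consider a sequence of weights $q_N$, in microscopic coordinates, with four properties.

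**(a)** There are real polynomials $h_N$ such that $e^{\operatorname{Re}h_N-q_N/2}$ converges locally uniformly to a positive function $s_\infty$. Also $\Delta q_N\le C$ on discs $D(0,r_N)$ with $r_N/\sqrt{\log N}\to\infty$. We take $s=e^{-q_N/2-i\operatorname{Im}h_N}$.

**(b)** $\|F\|\le C\|yF\|$ for all $F\in W_N$.

**(c)** $K_N$ converges locally uniformly to the reproducing kernel $K$ of a closed subspace $W\subset L^2(\mathbb C)$, and $K(x,x)>0$ for real $x$.

**(d)** There is no zero mode: if $F\in W$, $yF\in L^2$ and $yF\perp W$, then $F=0$.

Elements of $W_N$ are entire functions times the convergent weight in (a). The maximum principle and the theorems of Montel and Vitali therefore apply to them.

By (c), $K_N(\cdot,z)$ converges pointwise and its norm converges to that of the limit, so it converges in $L^2$. This has two consequences.

- Every element of $W$ is an $L^2$ limit of elements of $W_N$.
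- If $F_N\in W_N$ converges weakly, its limit lies in $W$ and the convergence is locally uniform.

Let $W^1$ be the Hilbert space of those $F\in W$ for which $\|F\|_1^2=\|F\|^2+\|yF\|^2$ is finite. Fix a real $x_0$. For $g\in W$ define the residual

$$
\varepsilon(g)=\sup\big\{|F(x_0)-\langle yF,g\rangle|\;:\;F\in W^1,\ \|F\|_1\le1\big\}.\tag{13}
$$

Suppose that $g(x_0)=0$, and choose $g_N\in W_N$ tending to $g$ in $L^2$. By subtracting a vanishing multiple of $K_N(\cdot,x_0)$ we can arrange $g_N(x_0)=0$. Let $d_N$ be the corresponding function in (8). By (b),

$$
\|d_N\|_1^2\le C\,|d_N(x_0)-\langle yd_N,g_N\rangle| .
$$

The right side is at most $C\|d_N\|_1$, so $\delta=\limsup\|d_N\|_1$ is finite.

Take a subsequence on which $\|d_N\|_1\to\delta$ and both $d_N$ and $yd_N$ converge weakly. The limit $d$ lies in $W^1$, with $\|d\|_1\le\delta$. Since $g_N$ converges strongly, the last inequality passes to the limit and gives $\delta^2\le C\varepsilon(g)\delta$. As $|d_N(z)|\le K_N(z,z)^{1/2}\|d_N\|$, it follows that

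$$
\limsup_{N\to\infty}|G_N(z,x_0)-g(z)|\le C\,|z-x_0|\,K(z,z)^{1/2}\,\varepsilon(g),\tag{14}
$$

with $C$ independent of $g$.

Next we show that $\varepsilon(g)$ can be made arbitrarily small with $g(x_0)=0$. Otherwise the Hahn–Banach theorem gives an $F\in W^1$ with $F(x_0)=1$ and $\langle yF,g\rangle=0$ for all such $g$. The reflection $F(z)\mapsto\overline{F(\bar z)}$ preserves $W$ and both conditions, so we may assume that $F$ is invariant under it. Then $|F|$ is even in $y$, and $\langle yF,F\rangle=0$.

On the other hand, the projection of $yF$ onto $W$ has the form $\gamma K(\cdot,x_0)$, so $\langle yF,F\rangle=\gamma$. Thus $\gamma=0$, which contradicts (d).

By (14), $G_N(z,x_0)$ is therefore a Cauchy sequence for all complex $z$ and real $x_0$. Equation (12) and Vitali's theorem extend the convergence to a complex second argument. We have proved the following.

*Under (a)–(d), $G_N$ converges locally uniformly on $\mathbb C^2$ to a kernel $G$ which depends only on $W$. For real $x_0$,*

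$$
G(z,x_0)=\lim_{j\to\infty}g_j(z)\quad\text{whenever } g_j\in W,\ \ g_j(x_0)\to0,\ \ \varepsilon(g_j)\to0.\tag{15}
$$

The condition $g_j(x_0)\to0$ suffices because we may subtract a vanishing multiple of $K(\cdot,x_0)$.

### D. Discussion

In the cases below the limiting Toeplitz operator has no bounded inverse, and $G(\cdot,x_0)$ does not decay along the real axis. Division by $z-x_0$ restores square integrability, and (8) shows that it also makes the problem coercive. The step from (8) to (14) is then a stability argument of the kind used for Galerkin approximations. No rate of convergence in (c) is needed, and translation invariance of the limit is not assumed.

## III. Strongly Non-Hermitian Case

In (2), let $Q$ be $C^2$, with $Q(\bar\zeta)=Q(\zeta)$ and $Q\ge(2+\alpha)\log|\zeta|$ for large $|\zeta|$, where $\alpha>0$. Fix $p$ with $\operatorname{Im}p\ge0$ and $\Delta Q(p)>0$. Rescale by

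$$
\zeta=p+\nu z/\lambda,\qquad\lambda=\sqrt{n\Delta Q(p)/4},\qquad|\nu|=1,
$$

with $\nu=\pm1$ if $p$ is real. We call $p$ a bulk point or a regular edge point if the rescaled density of the complex ensemble satisfies, for every $z$,

$$
K_N(z,z)\to\frac1\pi\qquad\text{or}\qquad K_N(z,z)\to\frac1{2\pi}\operatorname{erfc}(\sqrt2\,x),\tag{16}
$$

respectively.

This is our only asymptotic input, and it is known in the following generality. Let the droplet $S$ be the support of the equilibrium measure $\mu_Q$, which minimizes $\iint\log|\zeta-\zeta'|^{-1}d\mu\,d\mu+\int Q\,d\mu$. Call $Q$ regular if

- $Q$ is real analytic, and $\Delta Q>0$ on $S$;
- $S$ is a finite union of domains bounded by finitely many disjoint analytic Jordan curves;
- $Q(\zeta)-2\int\log|\zeta-\zeta'|\,d\mu_Q(\zeta')$ attains its minimum only on $S$.

For regular $Q$, every interior point of $S$ is a bulk point [12]. Every boundary point is a regular edge point, with $\nu$ the outward normal [13,14]. At a real boundary point this normal is real by symmetry.

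### A. Limiting Space

Taylor's formula gives $nQ=2\operatorname{Re}h_N(z)+2y^2+o(1)$ locally uniformly. Here $h_N$ is a quadratic polynomial, real if $p$ is real. So $s_\infty=e^{-y^2}$. Moreover $\Delta q_N=4\Delta Q(\zeta)/\Delta Q(p)$ is bounded for bounded $\zeta$. This gives (a).

We use the Bargmann transform in the form

$$
\mathcal B\varphi(z)=\int e_z(t)\varphi(t)\,dt,\qquad e_z(t)=(2/\pi^3)^{1/4}e^{-y^2-(z-t)^2}.\tag{17}
$$

It maps $L^2(\mathbb R)$ unitarily onto the square integrable functions of the form $e^{-y^2}\times$ entire. The exponent in (17) equals $-(x-t)^2-2iy(x-t)$. Plancherel's theorem in $y$ therefore shows that $y\mathcal B\varphi\in L^2$ exactly when $\varphi\in H^1(\mathbb R)$, and gives the first of the identities

$$
\langle y\mathcal B\varphi,\mathcal B\psi\rangle=\frac i2\int\varphi'\,\bar\psi\,dt,\qquad z\,\mathcal B\varphi=\mathcal B\big(t\varphi-\tfrac12\varphi'\big).\tag{18}
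$$

The second follows by integration by parts for $\varphi\in C_c^\infty$.

Let $I=\mathbb R$ in the bulk and $I=(-\infty,0)$ at the edge. As in [14,18], put $W=\mathcal BL^2(I)$. Its reproducing kernel is

$$
K_I(z,w)=\int_Ie_z(t)\overline{e_w(t)}\,dt,
$$

whose diagonal is the limit in (16). By (10) the $K_N$ are locally bounded, and a function analytic in $z$ and $\bar w$ is determined by its diagonal. Hence $K_N\to K_I$ locally uniformly, which is (c).

For a polynomial $f$ of degree less than $n$, and for $|\zeta|\ge1$,

$$
|f(\zeta)|^2\le|\zeta|^{2n-2}\max_{|\zeta'|=1}|f(\zeta')|^2\le|\zeta|^{2n-2}e^{Cn}\int_{|\zeta'|<2}|f|^2e^{-nQ}.
$$

The growth of $Q$ then gives, for a large fixed $R_0$ and large $n$,

$$
\int_{|\zeta|>R_0}|\zeta|^2|F|^2\le e^{-n}\int_{|\zeta|\le R_0}|F|^2\qquad(F\in W_N).\tag{19}
$$

For real $p$, integrating (10) over $|\zeta|\le R_0$ and adding (19) proves (b).

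### B. On the Real Axis

Let $p$ be real. An element $F=\mathcal B\varphi$ of $W^1$ has $\varphi\in H^1(\mathbb R)$ and $\varphi=0$ outside $I$. By (18) a zero mode has $\varphi'=0$ on $I$, so it vanishes. This is (d).

To find the limit, define on $I$ the bounded function

$$
\psi(t)=-i\int_I\operatorname{sgn}(t-t')\,e_{x_0}(t')\,dt' ,
$$

which satisfies $\bar\psi'=2ie_{x_0}$. Let $\theta_j(t)=\theta(t/j)$, where $\theta$ is a real smooth cutoff equal to one near zero. Put $g_j=\mathcal B(1_I\theta_j\psi)$. We integrate by parts in (18). There is no boundary term, because $\varphi(0)=0$ in the edge case. This gives

$$
F(x_0)-\langle yF,g_j\rangle=\int_I\varphi\,\Big[(1-\theta_j)e_{x_0}+\frac i2\theta_j'\bar\psi\Big]dt .
$$

The bracket has $L^2$ norm $O(j^{-1/2})$, so $\varepsilon(g_j)\to0$. Also $g_j(z)\to\int_Ie_z\psi$, which vanishes at $z=x_0$ by antisymmetry. By (15) and analytic continuation, $G_N$ converges to

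$$
G_I(z,w)=-i\int_I\!\int_I\operatorname{sgn}(t-t')\,e_z(t)\overline{e_w(t')}\,dt\,dt' .\tag{20}
$$

### C. Away From the Real Axis

Now let $\eta=\lambda\operatorname{Im}p\to\infty$. Sections II A and II B apply in the coordinate $i\eta+\nu z$, but we continue to label points by $z$. The height above the real axis is $v(z)=\eta+\operatorname{Im}(\nu z)$, and it replaces $y$ in (6) and (7).

We give $s$ the phase $-\operatorname{Im}h_N$ where $v>\eta/2$, and extend it symmetrically. Then $K_N\to K_I$ as above. The two consequences of (c) listed in section II C still hold, since they did not use the reflection symmetry.

Put $A_N=\eta G_N$. Let $z$ stay in a compact set, and let $u$ range over the region $|\zeta|\le R_0$. Equation (12) gives

$$
|A_N(u,z)|\le C\,\frac{\eta+|u|}{1+|v(u)|}.
$$

In this region $\eta\le|v(u)|+|u|$ and $|u|\le C\eta$. So $|A_N|\le C(1+|u|)$ and $|vA_N|\le C\eta$. Using (19) for the remaining region, we obtain

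$$
\big\|(1+|u|)^{-3}\,(1+|v|/\eta)\,A_N(\cdot,z)\big\|\le C .\tag{21}
$$

The kernels $A_N$ are locally bounded. Pass to any subsequence on which they converge locally uniformly, to $A$ say.

In (7), an entry with $u_a$ and $u_b$ in the same half plane is $O(\eta^{-2})$ by (12), and the other entries are $O(\eta^{-1})$. The Pfaffian therefore reduces to a determinant, and $\rho_k\to\det[A(z_j,z_l)]$.

All moments of the local counts are bounded, so these limits are the correlation functions of a point process. The kernel $A=\lim8\eta^2L$ is continuous and positive semidefinite, hence locally of trace class. The Macchi–Soshnikov theorem [19] states that a Hermitian, locally trace class kernel defines a point process only if $0\le A\le1$ as an operator. Thus $A^2\le A$. Testing this on approximate delta functions gives $\|A(\cdot,z)\|^2\le A(z,z)$, so $A(\cdot,z)\in\mathcal BL^2(\mathbb R)$.

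We first find the component of $A(\cdot,z)$ in $W$. Let $b(u)=u^3-1$. The functions $e_a$ at its three roots $a$ are linearly independent on $I$. For large $N$ we can therefore prescribe values at the roots by combinations of the $K_N(\cdot,a)$, and the coefficients converge when the values do.

Let $F\in\mathcal BC_c^\infty(I)$. By (18), $bF\in W$. Choose $g_N\in W_N$ which vanish at the roots and tend to $bF$ in $L^2$. Then $F_N=g_N/b$ lies in $W_N$, and $(1+|u|)^3(F_N-F)\to0$ in $L^2$; near the roots this follows from the maximum principle. By (6) and (21),

$$
F(z)=\lim\,\langle F_N,(v/\eta)A_N(\cdot,z)\rangle=\langle F,A(\cdot,z)\rangle .
$$

Such $F$ are dense in $W$, so the component is $K_I(\cdot,z)$.

At the edge we must also exclude a component orthogonal to $W$. Let $H_N$ be the combination of the $K_N(\cdot,a)$ which agrees with $A_N(\cdot,z)$ at the roots. It converges to some $H\in W$. By (21), the functions $(A_N(\cdot,z)-H_N)/b\in W_N$ are bounded in $L^2$. Hence

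$$
A(\cdot,z)=H+bF_*\qquad\text{with }F_*\in W .
$$

Let $\psi\in C_c^\infty(0,\infty)$. By (18), multiplication by $b$ acts as a differential operator and does not enlarge supports. So $\langle F,\bar b\,\mathcal B\psi\rangle=0$ for $F\in\mathcal BC_c^\infty(I)$. Since $\bar b\,\mathcal B\psi\in L^2$, this extends by density to $F=F_*$. Thus $A(\cdot,z)$ is orthogonal to every such $\mathcal B\psi$, and lies in $W$.

Every subsequence has the same limit, and so

$$
\eta\,G_N(z,w)\to K_I(z,w)\tag{22}
$$

locally uniformly.

## IV. Weakly Non-Hermitian Case

In (3) we make the following assumptions.

- $V$ is $C^2$, and $V\ge(2+\alpha)\log|X|$ for large $|X|$, where $\alpha>0$.
- $U(X,y)$ is $C^2$, nonnegative and even in $y$, and $U/|y|\to\infty$ as $|y|\to\infty$, uniformly in $X$.
- For bounded $X$, $\partial_y^2U\le C$ and $\partial_X^2U\le C(1+y^2)$.

An example is $U=a(X)y^2$, with $a$ any $C^2$ function bounded below by a positive constant.

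The equilibrium measure of $V$ on the line minimizes $\iint\log|X-X'|^{-1}d\mu\,d\mu+\int V\,d\mu$. It has compact support $S$ and, since $V$ is $C^2$, a continuous density $\sigma$ [20]. Fix $p$ with $\sigma(p)>0$, and put

$$
\zeta=p+z/n,\qquad\kappa=\pi\sigma(p).
$$

We need one result on Hermitian matrices. Let $\mathcal K_n$ be the reproducing kernel of the functions $fe^{-nV/2}$, $\deg f<n$, in $L^2(\mathbb R)$. Suppose that $\sigma$ and $V'$ are continuous near $p$ and $\sigma(p)>0$, as here. The theorems of Levin–Lubinsky and Totik [21] then give, for real $x$,

$$
k_n(x):=\frac1n\mathcal K_n\Big(p+\frac xn,\,p\Big)\to\frac{\sin\kappa x}{\pi x}.\tag{23}
$$

### A. Limiting Space

Band-limited limits of almost Hermitian complex ensembles are studied in [22]. We derive the form needed for (3) directly from (23).

Property (a) holds with $h_N=\frac12(nV(p)+V'(p)z)$ and $s_\infty=e^{-U(p,y)/2}$. Indeed,

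$$
\Delta q_N=V''/n+\partial_X^2U/n^2+\partial_y^2U
$$

is bounded above for bounded $\zeta$. We will show that the limiting space $W$ consists of the functions

$$
F_\varphi(z)=s_\infty(z)\int_{-\kappa}^{\kappa}e^{-itz}\varphi(t)\,dt,\qquad\varphi\in L^2(-\kappa,\kappa).\tag{24}
$$

Define $m(t)=\int e^{2ty-U(p,y)}dy$. Plancherel's theorem in $x$ gives

$$
\langle F_\varphi,F_\psi\rangle=2\pi\int\varphi\bar\psi\,m\,dt,\qquad\langle yF_\varphi,F_\psi\rangle=\pi\int\varphi\bar\psi\,m'\,dt .\tag{25}
$$

Let $\check V(\zeta)=2\int\log|\zeta-t|\,\sigma(t)\,dt+\text{const}$. The constant is chosen so that $\check V\le V$ on the line, with equality on $S$. For $F=fs\in W_N$, let $M^2$ be the maximum of $|f|^2e^{-nV}$ over $S$. The Bernstein–Walsh inequality [23] states that $|f|^2\le M^2e^{n\check V}$ in the whole plane. Writing out $\check V(X+iy/n)-\check V(X)$, we get

$$
\begin{aligned}
|f(z)|^2e^{-nV(X)}&\le M^2\,e^{-n(V-\check V)(X)}\,e^{|y|\beta_n(z)},\\
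\beta_n(z)&=\int\log(1+t^{-2})\,\sigma\big(X+t|y|/n\big)\,dt .
\end{aligned}\tag{26}
$$

Since $\int\log(1+t^{-2})\,dt=2\pi$, we have $\beta_n\le2\pi\max\sigma$ everywhere, and $\beta_n(z)\to2\kappa$ for fixed $z$.

By (10), $M\le C\min(\|F\|,\|yF\|)$. To prove (b) we need only consider the strip $|y|\le1$. Where $|X|\le R_0$ we integrate (10). For $R_0$ large, $V-\check V\ge\frac\alpha2\log|X|$ on $|X|>R_0$, so by (26) the rest of the strip contributes $o(1)M^2$. This proves (b).

Next let $F_N\in W_N$ be bounded in $L^2$. By (26), any locally uniform limit has the form $s_\infty f$, with $f$ entire and $|f|\le Ce^{\kappa|y|}$. Fatou's lemma and (10) show that $f\in L^2(\mathbb R)$. The Paley–Wiener theorem then puts the limit in $W$.

Conversely, we approximate the elements of $W$. Write $k_n=f_ne^{-nV/2}$, and let $M$ be the maximum belonging to $f_n$. Equation (26) and Cauchy's estimate give $|k_n'|\le CM$ within unit distance of the point where $M$ is attained. Hence

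$$
M^2\le C\int k_n^2\,dx=Ck_n(0)\le C .
$$

So $|f_ns|\le Ce^{-|y|}$ in the whole plane, by (26) and the growth of $U$. By (23) and Vitali's theorem, $f_ns\to s_\infty\sin(\kappa z)/(\pi z)$ locally uniformly.

For each integer $j\neq0$, Hurwitz's theorem gives zeros $a_n\to\pi j/\kappa$ of $f_n$. The functions $f_ns/(z-a_n)$ lie in $W_N$ and are dominated by $C_je^{-|y|}/(1+|x|)$. They therefore converge in $L^2$. The limit is a nonzero multiple of $s_\infty(b_j-b_0)$, where

$$
b_j(z)=\frac{\sin\kappa z}{z-\pi j/\kappa}.
$$

The $b_j$ have equal norms and form an orthogonal basis of the Paley–Wiener space. A vector orthogonal to every $b_j-b_0$ has all its coefficients equal, so it is zero. By (25) the norm of $W$ is equivalent to the Paley–Wiener norm. Hence every $F\in W$ is an $L^2$ limit of functions $F_N\in W_N$, and by (10) also a pointwise limit.

Finally, $K_N(\cdot,z)$ is bounded in $L^2$ by (10). Any subsequential limit $K_*$ lies in $W$ and satisfies $\langle F,K_*\rangle=\lim F_N(z)=F(z)$. It is therefore the reproducing kernel of $W$ at $z$. This proves (c).

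### B. Green's Function

The function $m'$ is odd and $m''>0$, so its only zero is a simple one at the origin. Equation (25) gives (d). For the trial functions take

$$
g_j(z)=s_\infty(z)s_\infty(x_0)\int_{1/j<|t|<\kappa}\frac{e^{-it(z-x_0)}}{\pi m'(t)}\,dt .
$$

They vanish at $x_0$ because $m'$ is odd. By (25),

$$
F_\varphi(x_0)-\langle yF_\varphi,g_j\rangle=s_\infty(x_0)\int_{|t|<1/j}e^{-itx_0}\varphi(t)\,dt ,
$$

so $\varepsilon(g_j)=O(j^{-1/2})$. By (15) and analytic continuation, $G_N$ converges to

$$
G_{\rm weak}(z,w)=-\frac i\pi\,s_\infty(z)s_\infty(w)\int_{-\kappa}^{\kappa}\frac{\sin t(z-\bar w)}{m'(t)}\,dt .\tag{27}
$$

## V. Multi-Point Correlation Functions

It remains to insert the limits in (7). In the statements below $\rho_k$ is measured in the microscopic coordinate, $k$ is any fixed integer, and convergence is uniform on compact subsets of $\mathbb C^k$. As before, $(u_1,\dots,u_{2k})=(z_1,\bar z_1,\dots,z_k,\bar z_k)$.

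### A. Strongly Non-Hermitian Case

Equations (20) and (22) give the following.

*Let $Q$ be as in section III, and let $p$ be a bulk point, with $I=\mathbb R$, or a regular edge point, with $I=(-\infty,0)$. If $p$ is real, then*

$$
\rho_k\to y_1\cdots y_k\,\operatorname{Pf}\big[G_I(u_a,\bar u_b)\big]_{a,b=1}^{2k}.\tag{28}
$$

*If $\operatorname{Im}p>0$, then*

$$
\rho_k\to\det\big[K_I(z_j,z_l)\big]_{j,l=1}^k .\tag{29}
$$

*For regular $Q$ this covers, up to conjugation, every point of the droplet.*

No rotational symmetry is required, and the droplet may have holes and several components. In the bulk, (20) evaluates to

$$
G_{\mathbb R}(z,w)=-i\sqrt{\frac2\pi}\;e^{-(\operatorname{Im}z)^2-(\operatorname{Im}w)^2}\operatorname{erf}\Big(\frac{z-\bar w}{\sqrt2}\Big),
$$

which is the Gaussian result [2,3,5]. In particular, the depletion of eigenvalues near the real axis has the same profile for all these potentials. The limits (29) are those of the complex Ginibre ensemble.

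If we put $f_z(t)=\int_{-\infty}^te_z$, then

$$
G_I=-i\int_I\big(f_z'\,\overline{f_w}-f_z\,\overline{f_w'}\big)\,dt,\qquad K_I=\int_If_z'\,\overline{f_w'}\,dt .
$$

Questions 1 and 2 of [9] ask whether this Wronskian form, and its relation to the complex kernel, hold for general potentials. For regular $Q$ the answer to both is yes.

### B. Weakly Non-Hermitian Case

Equation (27) gives the following.

*Let $V$ and $U$ be as in section IV, and let $\sigma(p)>0$. Then*

$$
\rho_k\to y_1\cdots y_k\,\operatorname{Pf}\big[G_{\rm weak}(u_a,\bar u_b)\big]_{a,b=1}^{2k}.\tag{30}
$$

*The limit depends on $V$ only through $\kappa=\pi\sigma(p)$, and on $U$ only through the profile $U(p,\cdot)$.*

As a check on the normalization, (27) gives $\int_{\mathbb R}y\,G_{\rm weak}(z,z)\,dy=\kappa/\pi=\sigma(p)$, the expected number of eigenvalues per unit length.

For $U(p,y)=ay^2$ we have $m(t)=\sqrt{\pi/a}\,e^{t^2/a}$. The limiting density of pairs is then

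$$
R_1=\frac14\Big(\frac a\pi\Big)^{3/2}y\,e^{-ay^2}\int_{-\kappa}^{\kappa}e^{-t^2/a}\,\frac{\sinh2ty}{t}\,dt .
$$

At $\kappa=1$ this is the density found by Hastings [3]. The crossover computed for Gaussian weights in [3,5,9] thus holds for every confining $C^2$ potential $V$, with no condition on the number of intervals in $S$. For a non-Gaussian profile, the factor $te^{t^2/a}$ is replaced by a multiple of $m'(t)$.

## VI. Conclusion

We have shown that the local correlations of the non-Hermitian symplectic ensemble are fixed by those of the complex ensemble with the same weight. Near the real axis this follows from the identity (8) and the bound (12), whenever conditions (a)–(d) hold. As a result the Gaussian limits are universal in the bulk and at regular soft edges at strong non-Hermiticity, and in the bulk at weak non-Hermiticity.

We have not treated hard edges, and the proof gives no rate of convergence. At the weakly non-Hermitian edge, and at singular real boundary points, section II reduces the problem to checking (a)–(d), which concern only the weight and the complex ensemble.
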